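\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Non-uniqueness of self-similar solutions to coagulation equations]{Non-uniqueness of mass-conserving self-similar solutions to coagulation equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Mass-conserving self-similar profiles of Smoluchowski's coagulation equation are expected to be determined by their mass and, for kernels of product type and homogeneity $\gamma$, to be asymptotic to a multiple of $x^{-(1+\gamma)}$ as $x\to0$. We show that both statements are false in general. For every $\gamma\in(0,1)$ we change the product kernel on a compact set of size ratios and obtain a smooth positive kernel with a continuum of profiles of unit mass that do not have this asymptotic form. The result is stable under perturbations of the kernel.
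\end{abstract}

\maketitle

\section{Introduction}

In Smoluchowski's model of coagulation, two clusters of sizes $\xi$ and $\xi'$ merge at a rate $K(\xi,\xi')$, and the number density $f$ of clusters evolves according to
\begin{equation}\label{coag}
\partial_t f(\xi,t)=\tfrac12\int_0^\xi K(\xi{-}\xi',\xi')f(\xi{-}\xi',t)f(\xi',t)\,d\xi'
-f(\xi,t)\int_0^\infty K(\xi,\xi')f(\xi',t)\,d\xi'\,.
\end{equation}
All kernels in this article are continuous, positive, symmetric and homogeneous,
\begin{equation}\label{hom}
K(ax,ay)=a^\gamma K(x,y)\qquad\text{for all }a,x,y>0\text{ and some }\gamma\in(0,1)\,.
\end{equation}
The standard example is the product kernel
\begin{equation}\label{product}
K_0(x,y)=x^\alpha y^\beta+x^\beta y^\alpha\,,\qquad 0<\alpha\le\beta\,,\quad\alpha+\beta=\gamma\,.
\end{equation}
The scaling theory of van Dongen and Ernst \cite{DE,Le} classifies kernels by their homogeneity and by their behavior for very different sizes. Kernels that behave like \eqref{product} belong to Class I.

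The scaling hypothesis asserts that solutions with finite mass become self-similar for large times, with a profile that depends only on the mass. For the constant kernel this is a theorem \cite{MP}. For non-solvable kernels such as \eqref{product}, profiles were constructed in \cite{EMR,FL}, and their uniqueness has been a basic open question since then. It has been proved for perturbations of the constant kernel with homogeneity zero \cite{NTV,T} and for inverse power law kernels \cite{L}. Conditional uniqueness results are given in \cite{CM}, and convergence to the profile is shown in \cite{CT} for small bounded perturbations of the constant kernel.

In the opposite direction, solutions for the diagonal kernel oscillate in general \cite{LNV}, and there is evidence of instabilities for kernels of homogeneity one \cite{HNV}. For certain kernels there are also stationary solutions with constant flux, and infinite mass, that are not power laws \cite{FLNV}. None of these results yields two different self-similar profiles with the same finite mass, and we know of no such example for homogeneity below one. Our purpose is to construct one.

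Mass-conserving self-similar solutions have the form $f(\xi,t)=s(t)^{-2}g(\xi/s(t))$, where we may assume $s'=s^\gamma$. Since $g$ is singular at the origin, its equation is written as a balance of mass fluxes,
\begin{equation}\label{profile}
z^2g(z)=\int_0^z dx\,x\,g(x)\int_{z-x}^\infty dy\,K(x,y)g(y)\,,\qquad z>0\,.
\end{equation}
If $g$ is a solution, then so is $a^{1+\gamma}g(a\,\cdot)$, and the mass $\int xg\,dx$ is multiplied by $a^{\gamma-1}$. The uniqueness problem therefore concerns solutions of unit mass. The same invariance singles out the function
\begin{equation}\label{hdef}
h(x)=x^{1+\gamma}g(x)\,.
\end{equation}
As a step towards uniqueness, Niethammer and Vel\'azquez \cite{NV} studied $h$ for all $C^1$ kernels that are positive for comparable sizes and bounded by a multiple of $K_0$, with $\beta<1/2$. They obtained positive upper and lower bounds for $h$ near the origin. They also stated the expectation, in line with \cite{DE,Le}, that $h(x)$ converges as $x\to0$ for every solution.

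Our main result shows that in this class of kernels both uniqueness and the convergence of $h$ fail.

\begin{theorem}\label{T.1}
Let $0<\alpha\le\beta$ and $\gamma=\alpha+\beta<1$. There exists a positive symmetric kernel $K\in C^\infty((0,\infty)^2)$ that satisfies \eqref{hom}, coincides with $K_0$ whenever $x/y$ lies outside a compact subset of $(0,\infty)$, and has the following property. Equation \eqref{profile} has a continuum of distinct positive continuous solutions $g$ with
\[
\int_0^\infty xg(x)\,dx=1\,,\qquad\int_0^\infty x^jg(x)\,dx<\infty\quad\text{for all }j\ge1\,,
\]
and
\begin{equation}\label{nolimit}
\liminf_{x\to0}h(x)<\limsup_{x\to0}h(x)\,.
\end{equation}
Furthermore, there exists $\delta>0$ such that the same holds for every continuous symmetric kernel $\tilde K$ of homogeneity $\gamma$ with $|\tilde K-K|\le\delta K$.
\end{theorem}

In particular, no profile attracts all solutions of unit mass for these kernels. By the last statement and the Weierstrass theorem one can also take as the kernel $K_0(x,y)P\big(xy/(x+y)^2\big)$ with a suitable polynomial $P$.

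The profiles that we construct consist of infinitely many peaks of $h$, separated by wide gaps. A structure of peaks and gaps was found formally in \cite{MNV} for $K_0$ with $\alpha=\beta\to0$, where the oscillations die out as $x\to0$. That picture is the starting point of our construction. The new observation is that the position of a peak need not be determined by the peaks to its right.

Let us explain this heuristically, with $\theta=1-\gamma$ and a small parameter $\eps$. A peak located at size $s$ has mass of order $s^\theta$. Consider a peak at size $1$. In self-similar variables its clusters drift towards smaller sizes, and most of them are recaptured by the peak. We choose $K$ such that recapture is efficient down to size $\eps$ and only a mass flux of order $\eps^{2\theta}$ escapes. This flux feeds the next peak, at size $s$ say, whose clusters are in turn absorbed by the first peak at a rate of order $K(s,1)$. Stationarity requires
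\begin{equation}\label{balance}
s^\theta K(s,1)\approx\eps^{2\theta}\,.
\end{equation}
If $K(\cdot,1)$ is not monotone, then \eqref{balance} can have several solutions. We arrange that both $s=\eps^{1.55}$ and $s=\eps^{1.75}$ are possible. By homogeneity the same choice occurs again behind each peak, and every sequence of choices gives a profile.

\begin{remark}
The kernel in Theorem \ref{T.1} is not monotone, and the theorem makes no statement about $K_0$ itself. It shows that uniqueness cannot follow from homogeneity, smoothness, positivity and two-sided power-law bounds, which are the usual assumptions in the theory. We distinguish the profiles by the positions of their second and later peaks. These are of order one in terms of $h$, but carry a small fraction of the mass. We do not study the stability of the profiles.
\end{remark}

\section{The kernel and an approximate problem}

\subsection{The kernel}

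For $0<r\le1$ we write $k(r)=K(r,1)$, so that $K(x,y)=y^\gamma k(x/y)$ for $x\le y$. We use a large parameter $L$ and the abbreviations
\[
\theta=1-\gamma\,,\qquad\eps=e^{-L}\,,\qquad\eta=\eps^\theta\,,\qquad\ell=\sqrt L\,.
\]
Constants $C,c>0$ depend only on $\alpha$ and $\gamma$. Throughout, $L$ is assumed to be sufficiently large, depending only on $\alpha$ and $\gamma$. We often use that $e^{C\ell}\eta^t\to0$ as $L\to\infty$ for each $t>0$.

For sizes that are not too different, our kernel will be close to
\begin{equation}\label{kstar}
K_*(x,y)=\frac{2x^\gamma y^\gamma}{x^\gamma+y^\gamma-(x+y)^\gamma}\,.
\end{equation}
The reason is that the equation for the $\gamma$-th moment is closed for $K_*$. This will determine the rate at which a peak absorbs small clusters. Since $1\le(1+r)^\gamma\le1+\gamma r$, the function $k_*(r)=K_*(r,1)$ satisfies
\begin{equation}\label{kstar2}
2\le k_*(r)\le2+Cr^\theta\,.
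\end{equation}
We call a kernel \emph{admissible} if
\begin{align}
&k\le k_*+1/L\ \text{ in }(0,1]\,,&&k\ge k_*-1/L\ \text{ in }[\eps,1]\,,\label{K1}\\
&k\ge\eta^{0.45}\ \text{ in }[\eps^2,1]\,,&&k\ge\eta^{0.25}\ \text{ in }[\eps^2,\eps^{1.7}]\,,\label{K2}\\
&k\le3\eta^{0.45}\ \text{ in }[2\eps^{1.7},\eps/2]\,,&&k\le3\eta^{0.25}\ \text{ in }[\eps^2/2,2\eps^{1.7}]\,,\label{K3}\\
&k(r)\le\min(\eps^2,3r^\alpha)\ \text{ in }(0,\eps^2/2]\,.\label{K4}
\end{align}
An admissible kernel satisfies $K(x,y)\le C\max(x,y)^\gamma$. Distinguishing the cases $y\le x$ and $y>x$ we deduce, for $t>0$,
\begin{equation}\label{increment}
K(x,y)\big((x+y)^t-x^t\big)\le C_t\,y\max(x,y)^{t-\theta}\,.
\end{equation}

We will obtain Theorem \ref{T.1} from the following more precise statement.

\begin{theorem}\label{T.2}
There are constants $R>1$ and $c,C>0$ such that the following holds for large $L$ and every admissible kernel. For each sequence $\sigma_1,\sigma_2,\ldots\in\{1.55,1.75\}$ there exist a positive continuous solution $g$ of \eqref{profile}, with finite moments of all orders $j\ge1$, and numbers $1=s_0>s_1>\dots$ such that
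\begin{equation}\label{windows}
s_n/s_{n-1}\in I_n:=\big[\eps^{\sigma_n+0.03},\eps^{\sigma_n-0.03}\big]\qquad\text{for }n\ge1
\end{equation}
and, for all $n\ge0$,
\begin{equation}\label{peaks}
\int_{s_n/R}^{Rs_n}h\,\frac{dx}x\ge c\,,\qquad
\int_{e^\ell s_{n+1}}^{e^{-\ell}s_n}h\,\frac{dx}x+\int_{e^\ell}^\infty h\,\frac{dx}x\le\frac C\ell\,.
\end{equation}
\end{theorem}

From now on the admissible kernel and the sequence $(\sigma_n)$ are fixed.

\subsection{An approximate problem}

To a measure $g$ we associate the measures
\[
\mu(dx)=x\,g(dx)\,,\qquad\nu(dx)=x^\gamma g(dx)=x^{-\theta}\mu(dx)\,,
\]
and we write $\mu(a,b]$ for $\mu((a,b])$. Equation \eqref{profile} says that $\mu$ is stationary for a tagged unit of mass that drifts with velocity $-x$ and jumps from $x$ to $x+y$ at rate $K(x,y)g(dy)$; this is the point of view of \cite{DFT}. We first solve a problem in which the distribution $p$ of the tagged mass is only required to be proportional to $\mu$ on each of finitely many blocks. The masses that $\mu$ gives to these blocks are confined to prescribed ranges. Afterwards we show that these constraints are not active.

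Fix $N\ge1$ and put $X=N/\eps$ and $\zeta=\eps^{1.01}$. Given $r_n\in I_n$ for $1\le n\le N$, we define
\[
s_0=1\,,\quad s_n=r_ns_{n-1}\,,\qquad z_{-1}=\eps^{-0.6}\,,\quad z_n=\zeta s_n\quad(0\le n\le N)\,,
\]
and the blocks
\[
B_{-1}=(z_{-1},X]\,,\qquad B_n=(z_n,z_{n-1}]\quad(0\le n\le N)\,.
\]
For a nonzero finite measure $g\ge0$ on $[z_N,X]$ we look for a measure $p=\delta_{z_N}+u(x)\,dx/x$ on $[z_N,X]$ such that
\begin{equation}\label{volterra}
u(z)=\int_{x<z}p(dx)\int_{y>z-x}K(x,y)\,g(dy)\,,\qquad z_N<z\le X\,.
\end{equation}
This is a linear Volterra equation with bounded kernel, so it has a unique bounded solution $u\ge0$. There are $y_0,c_0>0$, depending on $g$, with $u(z)\ge c_0\,p((z-y_0,z))$, and hence $u>0$. Multiplying \eqref{volterra} by $V'(z)$ and integrating, we find the equivalent formulation
\begin{equation}\label{weak}
\int_{(z_N,X]}xV'(x)\,p(dx)=\iint K(x,y)\big(V(\min(x+y,X))-V(x)\big)\,g(dy)\,p(dx)
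\end{equation}
for all Lipschitz functions $V$ on $[z_N,X]$.

\begin{lemma}\label{L.fixed}
There exist $r_n\in I_n$ and a measure $g$ on $(z_N,X]$ such that
\begin{equation}\label{fixed1}
\mu=\frac{s_n^\theta}{p(B_n)}\,p\ \text{ on }B_n\quad(0\le n\le N)\,,\qquad
\mu=\frac p{\max(p(B_0),p(B_{-1}))}\ \text{ on }B_{-1}\,,
\end{equation}
and such that, for $1\le n\le N$,
\begin{equation}\label{fixed2}
r_n\text{ is the point of }I_n\text{ closest to }\big(p(B_n)/p(B_{n-1})\big)^{1/\theta}\,.
\end{equation}
\end{lemma}

\begin{proof}
Consider the tuples $(r_1,\dots,r_N,\pi_{-1},\dots,\pi_N)$, where $r_n\in I_n$, where $\pi_0,\dots,\pi_N$ are probability measures on $[0,1]$, and where $\pi_{-1}$ is a nonnegative measure on $[0,1]$ of mass at most one. They form a convex set that is compact for the weak topology.

Given a tuple, we transport $\pi_{-1}$ and $s_n^\theta\pi_n$ to $\overline{B_{-1}}$ and $\overline{B_n}$ by increasing affine maps, let $\mu$ be the sum of the resulting measures, and solve \eqref{volterra}. We define a new tuple as follows. The new $r_n$ are given by \eqref{fixed2}. The new measures are the restrictions of $p/\max(p(B_0),p(B_{-1}))$ to $B_{-1}$ and of $p/p(B_n)$ to $B_n$, transported back to $[0,1]$.

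This map is continuous. Indeed, along a convergent sequence of tuples the endpoints of the blocks converge, $g$ converges weakly, and $u$ is uniformly bounded by Gronwall's lemma. Every weak-$*$ limit of $u$ satisfies \eqref{weak} for $V\in C^1$, and is therefore the solution for the limiting tuple. It remains to recall that $p(B_n)>0$. The Schauder--Tychonoff theorem now provides a fixed point.
\end{proof}

In Sections \ref{S.shape} and \ref{S.distance} we study the measures given by Lemma \ref{L.fixed}. All estimates will be uniform in $N$.

For $0\le n\le N$ we say that we work \emph{in the units of the $n$-th peak} if we divide sizes by $s_n$, the measure $\mu$ by $s_n^\theta$, and $p$ by $p(B_n)$. This only transports $\nu$, and \eqref{volterra} and \eqref{weak} keep their form. Since $\eps^{1.78}\le r_n\le\eps^{1.52}$, we have in these units
\begin{equation}\label{units}
\begin{gathered}
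B_n=(\zeta,Z]\quad\text{with}\quad\eps^{-0.51}\le Z\le\eps^{-0.77}\,,\qquad p=\mu\ \text{ on }B_n\,,\qquad\mu(B_n)=1\,,\\
\zeta^{-\theta}\mu(0,\zeta]\le2\eta^{0.51}\,,\qquad\nu(Y,Z]\le Y^{-\theta}\quad\text{for }Y\in B_n\,.
\end{gathered}
\end{equation}
In the original units the total mass of $\mu$ lies in $[1,3]$, and $\nu(B_{-1})\le\eta^{0.6}$. At this stage we know nothing about the size of $p$ outside $B_n$ in the units of the $n$-th peak.

\section{The shape of a peak}\label{S.shape}

\subsection{Uniform bounds}

Our first lemma plays the role of the bound on averages of $h$ in \cite{NV}. The choice of $K_*$ gives it a sharp constant.

\begin{lemma}\label{L.uniform}
For $0\le n\le N$ we have, in the units of the $n$-th peak,
\begin{equation}\label{nuupper}
\nu(B_n)\le C\,,\qquad\nu(\eps^{0.9},Z]\le\theta+C/L\,.
\end{equation}
Furthermore, for all $x>0$,
\begin{gather}
\nu(x,x/\eps]\le C\,,\qquad\mu(0,x]\le Cx^\theta\,,\label{global1}\\
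\int_{y>2x/\eps^2}K(x,y)\,g(dy)\le C\eps^2\,,\qquad\int_{y>x}K(x,y)\,g(dy)\le C\,.\label{global2}
\end{gather}
\end{lemma}

\begin{proof}
For $\zeta\le z\le1$ we use $V(x)=\min(\max(x,z),Z)^{-\theta}$ in \eqref{weak} and obtain
\begin{equation}\label{moment}
\theta\,\nu(z,Z]=\iint K(x,y)\big(V(x)-V(x+y)\big)\,g(dy)\,p(dx)\,,
\end{equation}
where the integrand is nonnegative. Let $A\subset(z,\eps^{-0.1}]$ be an interval such that $x/y\ge\eps$ for all $x,y\in A$. By symmetrization, \eqref{kstar} and \eqref{K1}, the contribution of $A\times A$ to \eqref{moment} is
\begin{equation}\label{square}
\tfrac12\iint_{A\times A}K(x,y)\big(x^\gamma+y^\gamma-(x+y)^\gamma\big)\,g(dx)\,g(dy)=(1+\omega)\,\nu(A)^2\,,\qquad|\omega|\le1/L\,.
\end{equation}
We apply this to $A_1=(\zeta,\eps^{0.9}]$ and $A_2=(\eps^{0.9},\eps^{-0.1}]$, and recall that $\nu(\eps^{-0.1},Z]\le\eta^{0.1}$. The choice $z=\zeta$ gives
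\[
\nu(A_1)^2+\nu(A_2)^2\le2\theta\big(\nu(A_1)+\nu(A_2)+\eta^{0.1}\big)\,,
\]
and the choice $z=\eps^{0.9}$ gives $(1-1/L)\nu(A_2)^2\le\theta\nu(A_2)+\eta^{0.1}$. This proves \eqref{nuupper}.

The remaining estimates do not depend on the choice of units, and we use the original ones. An interval $(x,x/\eps]$ meets at most two blocks. For $x\in B_n$ with $n\ge0$ we have $\mu(0,x]\le x^\theta\nu(B_n)+\mu(0,z_n]\le Cx^\theta$ by \eqref{units}, and for $x>z_{-1}$ we have $\mu(0,x]\le3$. This gives \eqref{global1}. Finally, $K(x,y)g(dy)=k(x/y)\nu(dy)$ for $y>x$. By \eqref{K4} and \eqref{global1} the first integral in \eqref{global2} is at most $C\sum_{i\ge2}\min(\eps^2,3\eps^{i\alpha})\le C\eps^2$. The range $x<y\le2x/\eps^2$ contributes at most $C$ to the second one.
\end{proof}

\subsection{The peak and the gap behind it}

We continue to work in the units of the $n$-th peak and put
\[
J=(e^{-\ell},e^\ell]\,,\qquad x_0=\eps e^\ell\,,\qquad x_1=e^{-2\ell}\,.
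\]
In the next two lemmas we assume that absorption by the blocks to the right is weak, in the sense that
\begin{equation}\label{hyp}
\Lambda(x):=\int_{y>Z}K(x,y)\,g(dy)\le\eta^{0.24}+\eta^{0.005}(x/Z)^\theta\qquad\text{for }0<x\le Z\,.
\end{equation}
Since \eqref{hyp} contains no unspecified constant, we will be able to verify it by induction without any growth of the constants.

\begin{lemma}\label{L.peak}
Assume \eqref{hyp}. Then, for a constant $R=R(\alpha,\gamma)>1$,
\begin{gather}
\mu(Y,Z]\le CY^{-\theta}+\eta^{0.23}\qquad\text{for }1\le Y\le Z\,,\label{uppertail}\\
\mu(1/R,R]\ge1/2\,,\label{core}\\
\nu(J)\ge\theta-C/\ell\,.\label{nulower}
\end{gather}
\end{lemma}

\begin{proof}
On $B_n$ we have $\nu(dz)=z^{-\theta}u(z)\,dz/z$. By \eqref{nuupper} there is therefore a point $z\in[\eps^{0.9},\eps^{0.8}]$ with $u(z)\le Cz^\theta\le C\eta^{0.8}$. For $1\le Y\le Z$ we use
\[
V(x)=Y^{-\theta}\min(\max(x,z),Y)^\theta
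\]
in \eqref{weak}. By \eqref{volterra}, the points $x\le z$ contribute at most $u(z)$ to the right-hand side. For $z<x\le Y$ we apply \eqref{increment} with $t=\theta$ if $y\le Z$, and \eqref{hyp} if $y>Z$. Since $\mu(0,Z]\le2$, this gives
\[
\theta\int_{(z,Y]}(x/Y)^\theta\,d\mu\le C\eta^{0.8}+CY^{-\theta}+\eta^{0.24}+\eta^{0.005}\int_{(z,Y]}(x/Y)^\theta\,d\mu\,.
\]
Hence $\mu(Y/2,Y]\le C(Y^{-\theta}+\eta^{0.24})$. Summing over at most $CL$ dyadic intervals we obtain \eqref{uppertail}. Estimate \eqref{core} follows from \eqref{uppertail} and \eqref{global1} if $R$ is large.

To prove \eqref{nulower} we return to \eqref{moment}, now with $e^{-\ell}\le z\le1/R$. We put $A=(z,\eps^{-0.1}]$ and estimate the contributions of the pairs $(x,y)\notin A\times A$. The integrand vanishes for $x>Z$, and there remain four cases.
\begin{itemize}
\item The pairs with $x\le z$ contribute at most $z^{-\theta}u(z)$, by \eqref{volterra}.
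\item For $y\le z<x\le Z$ the integrand is at most $Cx^{-2\theta}y$. These pairs contribute at most $Cz^{-\theta}\mu(0,z]$, by \eqref{nuupper}.
\item For $x,y\in(z,Z]$ the integrand is at most $Cx^{-\theta}y^\gamma$. The pairs with $\max(x,y)>\eps^{-0.1}$ thus contribute at most $C\eta^{0.1}$.
\item The pairs with $z<x\le Z<y$ contribute at most $\nu(B_n)\sup\Lambda\le C\eta^{0.005}$.
\end{itemize}
Together with \eqref{square} this yields
\begin{equation}\label{logistic}
\theta\nu(A)\le\nu(A)^2+Cz^{-\theta}\big(u(z)+\mu(0,z]\big)+C/L\,.
\end{equation}
By Fubini's theorem, \eqref{units} and \eqref{nuupper},
\[
\int_\zeta^1z^{-\theta}\big(u(z)+\mu(0,z]\big)\frac{dz}z\le C\nu(B_n)+C\zeta^{-\theta}\mu(0,\zeta]\le C\,.
\]
We can therefore choose $z\in[e^{-\ell},1/R]$ such that \eqref{logistic} reads $\theta\nu(A)\le\nu(A)^2+C/\ell$. Since $\nu(A)\ge R^{-\theta}/2$ by \eqref{core}, it follows that $\nu(A)\ge\theta-C/\ell$. As $\nu(e^\ell,Z]\le e^{-\theta\ell}$, this implies \eqref{nulower}.
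\end{proof}

We denote by $\Lambda_J(x)=\int_JK(x,y)\,g(dy)$ the rate of absorption by the peak. By \eqref{K1} and \eqref{nulower} it is at least $2\theta-C/\ell$ for $x_0\le x\le x_1$. This creates a gap behind the peak.

\begin{lemma}\label{L.gap}
Assume \eqref{hyp}. Then
\begin{gather}
\int_{(x_0,Z]}x^{-2\theta}\,d\mu\le e^{C\ell}\,,\qquad\int_{(0,x_0]}\Lambda_J\,dp\le e^{C\ell}\eta^2\,,\label{gap1}\\
p[\zeta,x_0]\le e^{C\ell}\eta^{1.55}\,,\label{gap2}\\
\nu(\zeta,y]\le e^{C\ell}\big(y^\theta+\eta^{0.54}\big)\qquad\text{for }\zeta\le y\le1\,,\label{gap3}\\
\nu(B_n\setminus J)\le C/\ell\,.\label{gap4}
\end{gather}
\end{lemma}

\begin{proof}
Choose $\kappa=2\theta-C/\ell$ such that $\Lambda_J\ge\kappa+1/\ell$ in $[x_0,x_1]$. We use $V(x)=\min(\max(x,x_0),x_1)^{-\kappa}$ in \eqref{weak} and keep only the jumps with $y\in J$, for which $V(x+y)=x_1^{-\kappa}$. We find
\[
\kappa\int_{(x_0,x_1]}x^{-\kappa}\,d\mu\ge\Big(\kappa+\frac1\ell\Big)\int_{(x_0,x_1]}\big(x^{-\kappa}-x_1^{-\kappa}\big)\,d\mu+\big(x_0^{-\kappa}-x_1^{-\kappa}\big)\int_{(0,x_0]}\Lambda_J\,dp\,,
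\]
and hence
\[
\frac1\ell\int_{(x_0,x_1]}x^{-\kappa}\,d\mu+\frac12x_0^{-\kappa}\int_{(0,x_0]}\Lambda_J\,dp\le3x_1^{-\kappa}\le3e^{4\ell}\,.
\]
For $\eps\le x\le1$ we have $x^{\kappa-2\theta}\le e^{CL/\ell}=e^{C\ell}$, and \eqref{gap1} follows.

By \eqref{K2} and \eqref{nulower} we have $\Lambda_J\ge c\eta^{0.45}$ in $[\zeta,x_0]$. Thus \eqref{gap1} implies \eqref{gap2}. Next, $\nu(\zeta,x_0]\le\zeta^{-\theta}p[\zeta,x_0]\le e^{C\ell}\eta^{0.54}$, and $\nu(x_0,y]\le e^{C\ell}y^\theta$ by \eqref{gap1}. This is \eqref{gap3}. Finally, \eqref{gap4} follows from \eqref{gap3} with $y=\eps^{0.9}$, together with \eqref{nuupper} and \eqref{nulower}.
\end{proof}

\begin{lemma}\label{L.induction}
Assumption \eqref{hyp} holds for all $0\le n\le N$. Moreover, in the units of the $n$-th peak we have for $x\le\zeta$
\begin{equation}\label{absorption}
\int_{y>\zeta}K(x,y)\,g(dy)\le\eta^{0.005}(x/\zeta)^\theta\,\mathbf 1_{\{x>\eps\zeta/2\}}+C\eta^{0.45}+3\eta^{0.25}S(x)\,,
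\end{equation}
where $S(x):=\nu\big(x/(2\eps^{1.7}),\,2x/\eps^2\big]\le C$.
\end{lemma}

\begin{proof}
The bound $S\le C$ follows from \eqref{global1}. For $n=0$ we have $\Lambda\le C\nu(B_{-1})\le C\eta^{0.6}$, so that \eqref{hyp} holds.

Suppose that \eqref{hyp} holds for some $n$. We split the integral in \eqref{absorption} according to the size of $x/y$. By \eqref{K3}, \eqref{global1} and \eqref{global2}, the part with $y\ge2x/\eps$ is at most $C\eta^{0.45}+3\eta^{0.25}S(x)+C\eps^2$. The remaining part is empty if $x\le\eps\zeta/2$. Otherwise, by \eqref{gap3} and $(x/\eps)^\theta=\eta^{0.01}(x/\zeta)^\theta$, it is bounded by
\[
C\nu(\zeta,2x/\eps]\le e^{C\ell}\big(\eta^{0.01}(x/\zeta)^\theta+\eta^{0.54}\big)\,.
\]
This proves \eqref{absorption}. If $n<N$, then $\zeta$ is the right endpoint of $B_{n+1}$. Hence \eqref{absorption}, written in the units of the next peak, implies \eqref{hyp} for $n+1$.
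\end{proof}

\section{The distance between peaks}\label{S.distance}

We now make \eqref{balance} rigorous by estimating $p(B_{n+1})/p(B_n)$ from above and from below. By Lemma \ref{L.induction}, all results of Section \ref{S.shape} are available for every block $B_0,\dots,B_N$.

\subsection{The upper bound}

\begin{lemma}\label{L.upper}
For $0\le n<N$ we have
\begin{equation}\label{upper}
p(B_{n+1})\le e^{C\ell}\eta^{\sigma_{n+1}}p(B_n)\,.
\end{equation}
For $0\le n\le N$ we have, in the units of the $n$-th peak,
\begin{equation}\label{below}
p(0,x_0]\le e^{C\ell}\eta^{1.55}\,.
\end{equation}
\end{lemma}

\begin{proof}
We work in the units of the $n$-th peak and write $r=r_{n+1}$ and $\sigma=\sigma_{n+1}$. By \eqref{core} for the next block, $p(r/R,Rr]\ge\frac12p(B_{n+1})$. For $x\in(r/R,Rr]$ and $y\in J$ we have $x/y\in[\eps^2,1]$. If $\sigma=1.75$, then $r\le\eps^{1.72}$, and hence also $x/y\le\eps^{1.7}$. In both cases \eqref{K2} and \eqref{nulower} give $\Lambda_J(x)\ge c\eta^{2-\sigma}$. Thus \eqref{upper} follows from the second estimate in \eqref{gap1}.

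To obtain \eqref{below} we add \eqref{gap2} to the masses of the blocks $B_{n+1},\dots,B_N$, which decrease geometrically by \eqref{upper}. The atom at $z_N$ is controlled by \eqref{gap2} for the last block.
\end{proof}

\subsection{The lower bound}

\begin{lemma}\label{L.lower}
For $0\le n<N$ we have
\begin{equation}\label{lower}
p(B_{n+1})\ge e^{-C\ell}\eta^{\sigma_{n+1}+0.02}p(B_n)\,.
\end{equation}
\end{lemma}

\begin{proof}
We use the same units and notation as in the previous proof. The idea is to test \eqref{weak} with a lower estimate for the probability that the tagged mass reaches the next peak before it is recaptured.

We begin with two bounds on the jump rates. For $q\ge3$ let
\[
E(x)=\int K(x,y)\min(1,qy/x)\,g(dy)\,.
\]
We split this integral at $y=\eps x$ and $y=x$, and use $\min(1,t)\le t^\gamma$ in the middle part. Lemma \ref{L.uniform} gives
\[
E(x)\le Cqx^{-\theta}\mu(0,\eps x]+Cq^\gamma\nu(\eps x,x]+C\le C(q\eta+q^\gamma+1)\,.
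\]
Since $\gamma<1$, we can fix $q=q(\alpha,\gamma)$ such that
\begin{equation}\label{E1}
E(x)\le q-1\qquad\text{for all }x>0\,.
\end{equation}
In the gap there is a better bound. Let $\zeta<x\le x_1$. By \eqref{kstar2}, \eqref{K1} and \eqref{nuupper}, the points $y\in J$ contribute at most $2\theta+C/L$ to $E(x)$. The other points contribute at most
\[
C\zeta^{-\theta}\mu(0,\zeta]+C\nu(B_n\setminus J)+\Lambda(x)\le C/\ell\,,
\]
by \eqref{units}, \eqref{gap4} and \eqref{hyp}. Thus, for some $\kappa=2\theta+C/\ell\le q$,
\begin{equation}\label{E2}
E(x)\le\kappa\qquad\text{for }\zeta<x\le x_1\,.
\end{equation}

We now define the continuous decreasing function
\[
V(x)=\begin{cases}
2-(x/\zeta)^\theta\,,&x\le\zeta\,,\\
(x/\zeta)^{-\kappa}\,,&\zeta\le x\le x_1\,,\\
V(x_1)(x/x_1)^{-q}\,,&x\ge x_1\,,
\end{cases}
\]
and put $D(x)=\int K(x,y)\big(V(x)-V(x+y)\big)\,g(dy)$. Since $V$ is decreasing, \eqref{weak} implies
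\begin{equation}\label{test}
\int_{(z_N,X]}-xV'(x)\,p(dx)\le\int D(x)\,p(dx)\,.
\end{equation}
For $x>\zeta$ we have $V(x+y)\ge V(x)(1+y/x)^{-q}$, and hence $D\le VE$. By \eqref{E1} and \eqref{E2},
\begin{equation}\label{right}
-xV'-D\ge0\quad\text{in }(\zeta,x_1)\,,\qquad-xV'-D\ge V\quad\text{in }(x_1,\infty)\,.
\end{equation}
For $x\le\zeta$ we use that $|V'(w)|\le C\zeta^{-\theta}w^{\theta-1}$ for almost all $w>0$. Applying \eqref{increment} for $y\le\zeta$ and \eqref{absorption} for $y>\zeta$, we find
\[
\begin{split}
D(x)&\le C\zeta^{-\theta}\mu(0,\zeta]+2\int_{y>\zeta}K(x,y)\,g(dy)\\
&\le2\eta^{0.005}(x/\zeta)^\theta\,\mathbf 1_{\{x>\eps\zeta/2\}}+C\eta^{0.45}+C\eta^{0.25}S(x)\,.
\end{split}
\]
The first term in the last line is smaller than $-xV'(x)=\theta(x/\zeta)^\theta$. It vanishes at the atom of $p$, which lies below $\eps\zeta/2$ because $n<N$. Therefore \eqref{test} and \eqref{right} give
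\[
\int_{x>x_1}V\,dp\le C\int_{(0,\zeta]}\big(\eta^{0.45}+\eta^{0.25}S\big)\,dp\,.
\]
By \eqref{core} the left-hand side is at least $\frac12V(R)\ge e^{-C\ell}\zeta^{2\theta}=e^{-C\ell}\eta^{2.02}$. Furthermore, \eqref{below} for the next block implies $p(0,\zeta]\le2p(B_{n+1})$. We conclude that
\begin{equation}\label{almost}
e^{-C\ell}\eta^{2.02}\le\eta^{0.45}p(B_{n+1})+\eta^{0.25}\int_{(0,\zeta]}S\,dp\,.
\end{equation}
If $\sigma=1.75$, then \eqref{lower} follows from \eqref{almost} and $S\le C$.

If $\sigma=1.55$, we have to show that the next peak hardly feels the larger of the two plateaus of $k$. We claim that
\begin{equation}\label{Sbound}
S(x)\le C(\eps^{1.7}/x)^{2\theta}+C\eta^{0.23}\qquad\text{for }x\le\zeta\,.
\end{equation}
Put $Y=x/(2\eps^{1.7})$. For $Y\le1$ the claim follows from $S\le C$. For $Y>1$ we have
\[
S(x)\le\nu(Y,Z]+\nu(Z,2\eps^{-0.99}]\,,
\]
and the first term is at most $CY^{-2\theta}+\eta^{0.23}$ by \eqref{uppertail}. If $n=0$, the second term is at most $\eta^{0.6}$. If $n\ge1$, the interval $(Z,2\eps^{-0.99}]$ is contained in $(\zeta,2\eps^{0.53}]$ in the units of the preceding peak, and the second term is at most $e^{C\ell}\eta^{0.53}$ by \eqref{gap3}. This proves \eqref{Sbound}.

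We now use $S\le C$ for $x\le rx_0$ and \eqref{Sbound} for $rx_0<x\le\zeta$. Applying \eqref{below} and \eqref{gap1} to the block $B_{n+1}$, and recalling that $r\ge\eps^{1.58}$, we obtain
\[
\int_{(0,\zeta]}S\,dp\le e^{C\ell}\big(\eta^{1.55}+(\eps^{1.7}/r)^{2\theta}+\eta^{0.23}\big)\,p(B_{n+1})\le\eta^{0.2}\,p(B_{n+1})\,.
\]
Inserting this into \eqref{almost} gives \eqref{lower}.
\end{proof}

\subsection{Consequences}

We return to the original units and normalize $p$ by $p(B_0)=1$.

\begin{lemma}\label{L.true}
We have $p=\mu$ on $(z_N,X]$ and $p(\{z_N\})\le s_N^\theta$. Moreover, for each integer $j\ge1$ the integral $\int x^{j\theta}\,d\mu$ is bounded uniformly in $N$.
\end{lemma}

\begin{proof}
By \eqref{upper} and \eqref{lower}, the number $(p(B_n)/p(B_{n-1}))^{1/\theta}$ lies in $I_n$. By \eqref{fixed2} it equals $r_n$. Hence $p(B_n)=s_n^\theta$, and $p=\mu$ on $B_0\cup\dots\cup B_N$. The bound for the atom follows from \eqref{gap2}.

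Next, \eqref{weak} with $V(x)=x^{j\theta}$ and \eqref{increment} give
\begin{equation}\label{moments}
\int_{(z_N,X]}x^{j\theta}\,dp\le C_j\iint\big(x^{(j-1)\theta}+y^{(j-1)\theta}\big)\,\mu(dy)\,p(dx)\,.
\end{equation}
For $j=1$ this implies $\eta^{-0.6}p(B_{-1})\le C(2+p(B_{-1}))$, so that $p(B_{-1})\le1$. By \eqref{fixed1} we then have $p=\mu$ on $B_{-1}$ as well. The moment bounds follow from \eqref{moments} by induction on $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T.2}]
We let $N\to\infty$. By \eqref{global1} and Lemma \ref{L.true} the measures $\mu$ are tight on $(0,\infty)$. Along a subsequence each $s_n$ converges, and $\mu$ converges narrowly to a measure that we again call $\mu=xg$. The limit satisfies $\mu(0,x]\le Cx^\theta$ and has finite moments of all nonnegative orders.

Let $V\in C^1(0,\infty)$ be such that $V'$ has compact support. The function $K(x,y)(V(x+y)-V(x))/y$ is continuous and bounded on $(0,\infty)^2$, and the mass of the atom of $p$ tends to zero. We can therefore pass to the limit in \eqref{weak} and obtain
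\[
\int xV'\,d\mu=\int V'(z)F(z)\,dz\,,\qquad F(z):=\int_{x<z}\mu(dx)\int_{y>z-x}K(x,y)\,g(dy)\,.
\]
Here $F$ is locally integrable, as one sees by taking $V'\ge0$. Thus $g$ has the density $F(z)/z^2$, which is \eqref{profile}. In particular $\mu$ has no atoms, so that \eqref{core} and \eqref{gap4} pass to the limit. Together with $\nu(e^\ell,\infty)\le3e^{-\theta\ell}$ and $\nu=h\,dx/x$ they give \eqref{peaks}.

It remains to check that $F$ is continuous and positive. From $\mu(0,x]\le Cx^\theta$ we get $g(w,\infty)\le Cw^{-\gamma}$. Hence, for $z$ in a compact subset of $(0,\infty)$ and with a constant $C'$ depending on this set,
\[
F(z)\le C'+C'\int_{z/2}^z(z-x)^{-\gamma}F(x)\,dx\,.
\]
Finitely many applications of Young's inequality show that $F$ is locally bounded. The part of $F(z)$ with $y\le w$ is then at most $C'\mu(0,w]$ for small $w$, and the part with $y>w$ is continuous in $z$ by dominated convergence. Thus $F$ is continuous.

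If the support of $g$ had a finite supremum $z_*$, then $F(3z_*/2)>0$, which is a contradiction. By \eqref{peaks} the support also accumulates at $0$. So $g$ has mass on both sides of every $z>0$, and $F(z)>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T.1}]
Fix a large $L$. We take
\[
k=k_*\ \text{ in }[\eps,1]\,,\qquad k=2\eta^{0.45}\ \text{ in }[2\eps^{1.7},\eps/2]\,,\qquad k=2\eta^{0.25}\ \text{ in }[\eps^2,\eps^{1.7}]\,,
\]
and we join these pieces by convex combinations with smooth cutoff functions. Below $\eps^2$ we continue $k$ as a smooth positive function such that $k\le2\eta^{0.25}$, such that $k(r)\le\min(\eps^2/2,2r^\alpha)$ for $r\le\eps^2/2$, and such that $k(r)=r^\alpha+r^\beta$ for all sufficiently small $r$. The resulting kernel $K$ is smooth, because it equals $K_*$ near the diagonal, and it equals $K_0$ for extreme ratios. For small $\delta$, every kernel $\tilde K$ as in the theorem satisfies \eqref{K1}--\eqref{K4}.

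For such a kernel and each sequence $(\sigma_n)$, let $g$ be the solution from Theorem \ref{T.2}. By \eqref{peaks},
\[
\liminf_{x\to0}h(x)\le\frac C{\ell L}<\frac c{2\log R}\le\limsup_{x\to0}h(x)\,,
\]
which is \eqref{nolimit}. Rescaling $g$ to unit mass replaces $h$ by a dilate of $h$ and preserves this property.

Finally, suppose that two sequences $(\sigma_n)$ and $(\sigma_n')$ lead to the same solution of unit mass, so that $h'(x)=h(ax)$ for the corresponding functions and some $a>0$. Since $C/\ell<c$, it follows from \eqref{peaks} that each interval $(as_n'/R,Ras_n')$ meets one of the intervals $[e^{-\ell}s_j,e^\ell s_j]$. Thus each of the points $\log(as_n')$ lies within distance $2\ell$ of one of the points $\log s_j$, and the converse holds by symmetry. Both sequences decrease in steps larger than $L$, so the $n$-th point of one is matched with the $n$-th point of the other. Consequently
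\[
\big|\log(s_n/s_{n-1})-\log(s_n'/s_{n-1}')\big|\le4\ell\qquad\text{for all }n\ge1\,.
\]
On the logarithmic scale the two possible intervals in \eqref{windows} have distance $0.14L$. Hence $\sigma_n=\sigma_n'$ for all $n$, and different sequences give different solutions of unit mass.
\end{proof}

\end{document}
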